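\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[numbers]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\hb}{\widehat{\beta}}
\newcommand{\tb}{\widetilde{\beta}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}

\title{The Sharp Dimension Threshold for Quantile Regression Inference,\\ Attained in One Pass with Linear Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

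\begin{document}
\maketitle

\begin{abstract}
We determine how many covariates are compatible with normal inference in linear quantile regression. For a Lipschitz error density, Chen, Liu and Zhang obtained asymptotic normality under a memory constraint when $p=o(n^{1/3}/(\log n)^{2/3})$. The weakest condition we know of, even with all data in memory, is $p=o(n^{3/8})$. We prove that an estimator with the classical normal limit, uniformly over the model, exists if and only if $p=o(\sqrt n\log n)$. Our estimator reads the data once, stores $O(p)$ numbers and needs only fourth moments of the covariates. For densities of H\"older smoothness $s\ge1$, the exact condition is $p=o(n^{s/(s+1)}\log n)$. The minimax rate for a coefficient is $n^{-1/2}+\{p/(n\log n)\}^{(s+1)/2}$ for all $p$ up to $n$ divided by a power of $\log n$. The logarithm is gained by evaluating a band-limited score at a complex combination of two independent pilot estimators.
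\end{abstract}

\section{Introduction}

A regression problem with very many observations often has many covariates as well. Two limitations then arise together. The data may not fit in memory, and the normal approximation behind confidence intervals may fail because the dimension is too large. This paper studies both limitations for quantile regression (QR).

Let $(X_i,Y_i)$, $1\le i\le n$, be i.i.d.\ observations from the model
\begin{equation}\label{model}
Y=X'\beta+\epsilon,\qquad \pr(\epsilon\le0\mid X)=\tau,
\end{equation}
where $X\in\R^{p+1}$ has first coordinate $1$ and $\tau\in(0,1)$ is fixed. Write $f(\cdot|x)$ for the conditional density of $\epsilon$, and put $D=\E[XX'f(0|X)]$. Inference about a contrast $v'\beta$ rests on the limit
\begin{equation}\label{clt}
\frac{\sqrt n\,v'(\hb-\beta)}{\sigma_v}\Rightarrow N(0,1),\qquad
\sigma_v^2=\tau(1-\tau)\,v'D^{-1}\E[XX']D^{-1}v,
\end{equation}
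which the classical QR estimator satisfies when $p$ is fixed.

Chen, Liu and Zhang \cite{CLZ19} considered a memory that holds $m$ observations. Their linear estimator (LEQR) refines an initial fit through several rounds of aggregation. For Lipschitz $f$, they proved \eqref{clt} when $n=O(m^A)$, $p=o(m^a)$ for some $a<1$, and $p=o(n^{1/3}/(\log n)^{2/3})$. Their result leaves the following question.

\begin{center}
\fbox{\parbox{0.85\textwidth}{For exactly which $p$ can an estimator satisfy \eqref{clt}, and how much memory does it take to cover that whole range?}}
\end{center}

For Lipschitz densities the answer is
\begin{equation}\label{thr}
p=o(\sqrt n\,\log n),
\end{equation}
and room for a constant number of observations is enough. More precisely, we prove three results.
\begin{enumerate}
\item Under \eqref{thr}, a one-pass estimator satisfies \eqref{clt}. It stores $O(p)$ numbers, takes $O(np)$ operations and requires only bounded fourth moments of the covariates.
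\item If \eqref{thr} fails, no estimator satisfies \eqref{clt} uniformly over the model, whatever its memory. The obstruction already occurs with Gaussian covariates and independent errors.
\item For H\"older smoothness $s\ge1$ and $2\lceil s\rceil+2$ bounded moments, the exact condition is $p=o(n^{s/(s+1)}\log n)$. We also find the minimax rate on both sides of this threshold.
\end{enumerate}

The threshold comes from a deconvolution problem. A residual computed from a pilot estimator is the true error plus nearly Gaussian noise of size $\sqrt{p/n}$. Ignoring this noise produces a bias of order $p/n$ when $f$ is Lipschitz, which suggests a barrier at $p\asymp\sqrt n$. However, Gaussian noise can be removed down to the resolution $\sqrt{p/(n\log n)}$ at a small cost in variance. Our lower bound shows that finer features of $f$ cannot be detected.

\subsection{Organization and notations}

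Section \ref{sec:rel} discusses earlier work. Section \ref{sec:meth} constructs the estimator, Section \ref{sec:th} states the results, and Section \ref{sec:con} lists what remains open. The upper bounds are proved in Appendix \ref{app:up} and the lower bounds in Appendix \ref{app:low}.

We write $d=p+1$, $\ell=\log n$, $\ii=\sqrt{-1}$ and $\psi(t)=I\{t>0\}+\tau-1$. The conditional distribution function of $\epsilon$ is $F(\cdot|x)$. The symbol $\|\cdot\|$ denotes the Euclidean or spectral norm, and $\|\xi\|_{L^a}=(\E|\xi|^a)^{1/a}$. For an index set $\cH$, let
\[
S(\cH)=|\cH|^{-1}\sum_{i\in\cH}X_i\psi(\epsilon_i),\qquad S_n=S(\{1,\dots,n\}).
\]
Positive constants $c,C,C_1,\dots$ depend only on $\tau$ and on the parameters $s,K$ of the model class in Section \ref{sec:th}. All bounds are asserted for $n\ge n_0(s,K,\tau)$.

\section{Related works}\label{sec:rel}

For the classical QR estimator, normal approximation in growing dimension is known when $p^3/n\to0$ up to logarithmic factors \cite{Welsh,HeShao,PanZhou}. He, Pan, Tan and Zhou \cite{HPTZ} reached $p^{8/3}/n\to0$ by convolution smoothing, with sub-Gaussian covariates and all data available. This is the weakest condition we know of for Lipschitz densities. A coverage bias of order $p/n$ in QR was identified in \cite{Bai}; see \cite{Gibbs} for corrections aimed at prediction. Distributed QR is studied in \cite{VCC,CLZ19,TBZ}, and online QR by stochastic subgradients in \cite{LLSS,SXZ,WLWW}.

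More is known for smooth problems. The jackknife gives normality for smooth $Z$-estimators up to about $p=n^{2/3}$ \cite{Lin}. Koltchinskii and Li \cite{KL} estimate functionals of smoothness $s+1$ at the rate $n^{-1/2}+(p/n)^{(s+1)/2}$ by Taylor expansions in independent base estimators; see also \cite{CK}. In those problems the smooth function is known and can be differentiated. In QR the score is discontinuous, and all smoothness comes from the unknown density.

Our construction borrows several ideas. The repeated refinement of a linearized smoothed score follows \cite{CLZ19}, and the products of independent estimates in its higher-order terms follow \cite{KL}. Removing Gaussian noise by adding imaginary noise is due to Stefanski \cite{Stef}. Its version for replicated measurements is in \cite{SND}, and it was applied to QR with mismeasured covariates in \cite{WSZ}. Applying an inverse Hessian through a stochastic recursion appears in \cite{ABH,CLZ22}. Deconvolution of high-dimensional residuals was proposed for the bootstrap in \cite{EKP}. Logarithmic rates and gains of a similar origin occur in Gaussian deconvolution \cite{Fan} and in the estimation of nonsmooth functionals \cite{LNS,CaiLow}. What is new here is the use of complex noise to cancel the pilot's own estimation error, its analysis under weak moment conditions, and the matching lower bound.

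\section{Methodology}\label{sec:meth}

Fix a smoothness level $s\ge1$ and let $\kappa=\lceil s\rceil$. The Lipschitz case is $s=\kappa=1$. The method has one tuning parameter $\alpha$, the fraction of the data in each auxiliary block. Put
\[
\varrho=\sqrt{d/n},\qquad \delta=(d/n)^{1/10},\qquad \bar X=X\,I\{\|X\|\le\sqrt d/\delta\}.
\]

\subsection{A score evaluated at a complex pilot}

We smooth the indicator with the entire function
\[
H(z)=\frac12+\frac1\pi\int_0^1\chi(\omega)\frac{\sin\omega z}{\omega}\,d\omega,\qquad \chi(\omega)=(1-\omega^{2\kappa})^{\kappa+3}.
\]
To see why complex arguments help, let $Z_1,Z_2$ be i.i.d.\ centered normal variables and $W=\frac{1+\ii}2Z_1+\frac{1-\ii}2Z_2$. The squares of the two coefficients add to zero, so $\E e^{\ii\omega W}=1$ and $\E H(u+W)=H(u)$. The noise therefore causes no bias, and its variance need not be known. The cost is a factor in the variance that is exponential in $\Var(Z_1)$. This factor is a small power of $n$ as long as $\Var(Z_1)$ is a small multiple of $\log n$.

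Accordingly, for $\lambda\in\{1,\ell\}$ we use the bandwidth
\begin{equation}\label{band}
h(x)=\bar h\Big(1+\frac{\|x\|}{\sqrt d}\Big),\qquad \bar h=\frac{\varrho}{\alpha\sqrt\lambda}.
\end{equation}
The smaller of the two values of $\bar h$ is denoted by $h_*=\varrho/(\alpha\sqrt\ell)$. Given a pilot $\tb\in\mathbb C^d$ and corrections $\gamma_1,\dots,\gamma_\kappa\in\R^d$, define
\begin{equation}\label{score}
\Psi(x,y)=\tau-1+\re\sum_{k=0}^{\kappa}\frac{(-1)^k}{k!}H^{(k)}\Big(\frac{y-x'\tb}{h(x)}\Big)\prod_{j=1}^k\frac{x'\gamma_j}{h(x)},
\qquad
U=\frac1{|\cH|}\sum_{i\in\cH}\bar X_i\Psi(X_i,Y_i).
\end{equation}
The corrections account for the bias of the pilot. For $\kappa=1$, $\Psi$ is linear in $\gamma_1$, as in LEQR.

\subsection{The one-pass estimator}

Let
\[
N=\lfloor\alpha n\rfloor,\quad T=\lceil2\ell^4\rceil,\quad B=\lfloor N/T\rfloor,\quad q=5\kappa,\quad Q=1+\kappa+\dots+\kappa^{q-1}.
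\]
The stream is cut into consecutive blocks, and each block is used once. There are $3Q+q+1$ blocks of size $N$ and one main block $\cH_*$ that holds the remaining observations. We always take $\alpha\le1/(6Q+2q+2)$, so that $|\cH_*|\ge n/2$. A block used for an iteration is divided into $T$ batches $\mathcal B_1,\dots,\mathcal B_T$ of size $B$, and any leftover observations are skipped.

\medskip\noindent\textbf{Step 1 (warm start).} On the first block, set $b_0=0$ and $R_t=e^{\ell^2}(1-\ell^{-2})^t$, and iterate
\[
b_t=b_{t-1}+\frac{\max(1,R_{t-1})}{\ell}\cdot\frac1B\sum_{i\in\mathcal B_t}X_i\psi(Y_i-X_i'b_{t-1}),\qquad t=1,\dots,T.
\]
Let $\hb_0=b_T$.

\medskip\noindent\textbf{Solver.} Given a vector $u$ and a fresh block, set $w_0=0$ and iterate
\begin{equation}\label{solver}
w_t=w_{t-1}+\frac{u-V_tw_{t-1}}{\ell},\qquad
V_t=\frac1B\sum_{i\in\mathcal B_t}\bar X_i\bar X_i'\,\frac{I\{|Y_i-X_i'\hb_0|\le\delta\}}{2\delta}.
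\end{equation}
Then $w_T=Mu$ for a matrix $M$ that depends only on the block and on $\hb_0$. Neither $M$ nor $V_t$ is ever formed, and several vectors $u$ can be processed together. We use $q+1$ solver blocks, with matrices $M_0,\dots,M_q$.

\medskip\noindent\textbf{Step 2 (pilots).} On each of the next $2Q$ blocks compute $u_a=N^{-1}\sum_i\bar X_i\psi(Y_i-X_i'\hb_0)$. Use one solver block to obtain $\hb_{0,a}=\hb_0+M_0u_a$ for all $a\le 2Q$. Form the $Q$ complex pilots
\[
\tfrac{1+\ii}2\,\hb_{0,2a-1}+\tfrac{1-\ii}2\,\hb_{0,2a},\qquad a=1,\dots,Q.
\]

\medskip\noindent\textbf{Step 3 (refinement).} Start with $\kappa^q$ corrections equal to zero. In round $g=1,\dots,q$, divide the current corrections into $\kappa^{q-g}$ groups of size $\kappa$. For each group $(\gamma_1,\dots,\gamma_\kappa)$, take an unused pilot $\tb$ and a fresh block $\cH$, and compute $U$ from \eqref{score}. Then use one solver block to replace each group by the single correction
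\begin{equation}\label{update}
\gamma^+=\gamma_1+M_gU.
\end{equation}
Rounds $g<q$ use $\lambda=1$. Round $q$ has one group, and uses $\lambda=\ell$ and $\cH=\cH_*$.

\medskip\noindent\textbf{Output.} With the pilot and the correction of round $q$, return $\hb=\re\tb+\gamma^+$.

\medskip
Since $Q$ depends only on $s$, the algorithm keeps a constant number of $d$-vectors. Each observation costs $O(d)$ arithmetic operations and $O(1)$ evaluations of $H$ and its derivatives. To estimate $\sigma_v^2$ in the same pass, we feed $v$ to the first solver and set
\[
\widehat\sigma_v^2=\tau(1-\tau)|\cH_*|^{-1}\sum_{i\in\cH_*}(X_i'M_0v)^2 .
\]

\section{Theoretical results}\label{sec:th}

\subsection{Asymptotics for the one-pass estimator}

Let $\cP=\cP_n(s,K)$ be the set of distributions that satisfy \eqref{model} and the following conditions.
\begin{enumerate}
\item[(C1)] For every $x$, the density $f(\cdot|x)$ is $K$-Lipschitz and $\kappa-1$ times differentiable, with
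\[
|f^{(\kappa-1)}(t|x)-f^{(\kappa-1)}(t'|x)|\le K|t-t'|^{s-\kappa+1}.
\]
Moreover, $\lambda_{\min}(D)\ge1/K$.
\item[(C2)] $\|\theta'X\|_{L^{2\kappa+2}}\le K$ for every unit vector $\theta$.
\item[(C3)] $\|\beta\|\le n^{\log n}$.
\end{enumerate}
For $s=1$, (C1) is the density condition of \cite{CLZ19}, and (C2) follows from either of their two moment conditions. Condition (C3) replaces their assumption of a consistent initial estimator; see Remark \ref{rem:init}. For the upper bounds we also assume
\begin{equation}\label{range}
d\le n/\ell^{10\kappa+70},\quad\text{that is,}\quad\delta\le\ell^{-\kappa-7},\qquad\text{and}\qquad\alpha\ge1/\ell.
\end{equation}

Let $\mathcal F$ be the $\sigma$-field generated by the first block and all solver blocks. Given $\mathcal F$, the vectors $\hb_{0,a}$ are i.i.d. We denote their conditional bias by $\mu=\E(\hb_{0,1}\mid\mathcal F)-\beta$. The first proposition describes the preliminary steps, and the second describes one round of refinement.

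\begin{proposition}\label{p1}
Under (C1)--(C3) and \eqref{range}, there is an event $\mathcal E\in\mathcal F$ with $\pr(\mathcal E)\ge1-C/\ell$ on which
\[
\|\hb_0-\beta\|\le\ell^6\varrho,\qquad\max_{0\le g\le q}\|M_g-D^{-1}\|\le C\delta,\qquad\|\mu\|\le C\delta\ell^6\varrho\le h_*.
\]
\end{proposition}

\begin{proposition}\label{p2}
Assume (C1)--(C3) and \eqref{range}, and work conditionally on $\mathcal F$, on the event $\mathcal E$. Let $\tb$ be a pilot. Let $\gamma_1,\dots,\gamma_\kappa$ be i.i.d.\ and independent of the observations used in $\tb$. Suppose that $\|\Cov(\gamma_1)\|\le C_0/N$ and that $\nu=\mu+\E\gamma_1$ satisfies $\|\nu\|\le h_*$. Let $\cH$ be a fresh block with $|\cH|\ge N$. Then, for $\lambda\in\{1,\ell\}$,
\[
U=S(\cH)-D(\re\tb+\gamma_1-\beta)+R,
\]
where
\[
\|\E R\|\le C\Big(\delta\|\nu\|+\bar h^{s+1}+\frac\delta{\sqrt n}\Big),\qquad
\|\Cov(R)\|\le Ce^{C_1\alpha\lambda}\frac{\delta^2}N.
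\]
The constant $C$ may depend on $C_0$, but $C_1$ does not.
\end{proposition}

Each round thus multiplies the bias by $O(\delta)$, until it reaches the level set by the bandwidth. Iterating gives a Bahadur representation.

\begin{theorem}\label{t1}
There is $\alpha_0=\alpha_0(s,K,\tau)>0$ such that, under (C1)--(C3), \eqref{range} and $\alpha\le\alpha_0$,
\[
\hb-\beta=\frac{D^{-1}}n\sum_{i=1}^nX_i\psi(\epsilon_i)+r_n,\qquad
\sup_{\|v\|=1}\E\big[(v'r_n)^2I_{\mathcal E}\big]\le C\Big\{\frac\alpha n+\Big(\frac d{\alpha^2n\log n}\Big)^{s+1}\Big\}.
\]
\end{theorem}

\subsection{The sharp threshold and the minimax rate}

The lower bounds require $K\ge K_0(s,\tau)$, so that $\cP$ contains Gaussian models and small perturbations of them. Let $\Phi$ be the standard normal distribution function and $e_1$ the first coordinate vector. Our main result is the following.

\begin{theorem}\label{t2}
Let $s\ge1$ and $p=p_n$.
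\begin{enumerate}
\item[(i)] Suppose that $p=o(n^{s/(s+1)}\log n)$, and take
$\alpha=\max\{(d/(n^{s/(s+1)}\ell))^{1/3},1/\ell\}$. Then
\begin{equation}\label{unif}
\sup_{P\in\cP}\ \sup_{v\ne0}\ \sup_{t\in\R}\Big|\pr\Big(\frac{\sqrt n\,v'(\hb-\beta)}{\sigma_v}\le t\Big)-\Phi(t)\Big|\to0.
\end{equation}
The same holds with $\widehat\sigma_v$ in place of $\sigma_v$.
\item[(ii)] Suppose that $K\ge K_0$ and $\limsup_np/(n^{s/(s+1)}\log n)>0$. Then no sequence of estimators satisfies \eqref{unif}, even for the single vector $v=e_1$.
\end{enumerate}
\end{theorem}

The tuning in part (i) does not involve $K$. The next theorem describes what is achievable beyond the threshold.

\begin{theorem}\label{t3}
Let $\Delta_n=n^{-1/2}+\{d/(n\log n)\}^{(s+1)/2}$.
\begin{enumerate}
\item[(i)] If $d\le n/\ell^{10\kappa+70}$ and $\alpha=\alpha_0$, then for all $t>0$,
\[
\sup_{P\in\cP}\sup_{\|v\|=1}\pr\big(|v'(\hb-\beta)|>t\Delta_n\big)\le C/t^2+C/\ell.
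\]
\item[(ii)] If $d\le n$ and $K\ge K_0$, then every estimator $\widehat T$ based on the full sample satisfies
\[
\sup_{P\in\cP}\pr\big(|\widehat T-e_1'\beta|\ge c\Delta_n\big)\ge1/3.
\]
\end{enumerate}
\end{theorem}

\begin{remark}[Initialization]\label{rem:init}
Condition (C3) concerns only the starting point $0$. Suppose that a vector $b$ within distance $n^{\log n}$ of $\beta$, with probability tending to one, is computed from $o(n)$ observations. We can run the algorithm on the other observations with responses $Y_i-X_i'b$, and add $b$ to the output. Then \eqref{clt} holds without (C3). The lower bounds use only models with $\|\beta\|\le1$.
\end{remark}

\begin{remark}[Comparison with LEQR]
For $s=1$, Theorem \ref{t2} enlarges the range of $p$ in \cite{CLZ19} to the largest possible one. It also removes both conditions on $m$, because the memory needed is that of a constant number of observations. Theorem \ref{t1} bounds the remainder along each fixed direction, which is what \eqref{clt} requires. It does not improve the Euclidean remainder $(p/n)^{3/4}\sqrt{\log n}$ of the multi-pass LEQR, which is smaller when $p$ is small.
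\end{remark}

\section{Conclusions and future works}\label{sec:con}

For every smoothness level $s\ge1$, we have found the exact range of dimensions in which the classical normal limit is attainable in QR. One pass and linear memory suffice on all of it. The results are theoretical. The constants and logarithmic factors in the algorithm were chosen to simplify the proofs, and we make no claim about performance at moderate sample sizes.

Three questions are not settled here. The first is the minimax rate when $p$ is within a power of $\log n$ of $n$, where we have only the lower bound. The second is the case $s<1$. The third is the exact range of validity of the classical QR estimator, which by Theorem \ref{t2}(ii) cannot exceed ours.

\appendix

\section{Proof of technical results}\label{app:up}

We use two standard inequalities.
\begin{itemize}
\item \emph{Matrix Bernstein} \cite[Theorem 1.4]{Tropp}. If $A_i$ are independent, centered, symmetric $d\times d$ matrices with $\|A_i\|\le L$, then
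\[
\pr\Big(\Big\|\sum_i A_i\Big\|\ge t\Big)\le2d\exp\Big\{-\frac{t^2}{2\|\sum_i\E A_i^2\|+2Lt/3}\Big\}.
\]
\item \emph{Efron--Stein} \cite[Theorem 3.1]{BLM}. Let $\Xi$ be a square integrable function of independent variables, and let $\Xi_j$ be any square integrable function of all but the $j$th. Then $\Var(\Xi)\le\sum_j\E(\Xi-\Xi_j)^2$.
\end{itemize}
Throughout, $\theta$ is a real unit vector. A $K$-Lipschitz density is bounded by $\sqrt K$. Hence $\|D\|\le C$, $\E[XX']\succeq D/\sqrt K$ and $c\le\sigma_\theta\le C$. Minkowski's inequality and (C2) give $\big\|\,\|X\|\,\big\|_{L^{2\kappa+2}}\le K\sqrt d$. Put $\bar D=\E[\bar X\bar X'f(0|X)]$. The Cauchy--Schwarz and Markov inequalities yield
\begin{equation}\label{trunc}
\E\{\theta'(X-\bar X)\}^2\le C\delta^2,\qquad\|\bar D-D\|\le C\delta^2.
\end{equation}
We also use $\varrho=\delta^5$, $N\ge\alpha n/2$, $B\ge cn/\ell^5$ and $\varrho/\sqrt\ell\le h_*\le\bar h\le\ell\varrho$.

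\subsection{Proof of Proposition \ref{p1}}

\emph{Warm start.} Let $\Gamma(u)=\E[X\{F(X'u|X)-\tau\}]$. By (C1) and (C2), $\|\Gamma(u)\|\le C\min(1,\|u\|)$ and $\|\Gamma(u)-Du\|\le C\|u\|^2$. Thus $\theta'\Gamma(t\theta)\ge t/(2K)$ for $0\le t\le c$. Since $t\mapsto\theta'\Gamma(t\theta)$ is nondecreasing,
\[
u'\Gamma(u)\ge c\|u\|\min(1,\|u\|)\qquad\text{for all }u.
\]
The batch average in step $t$ equals $-\Gamma(b_{t-1}-\beta)+\xi_t$, where $\E\|\xi_t\|^2\le Cd/B$. By Markov's inequality, $\max_t\|\xi_t\|\le\ell^5\varrho$ except on an event of probability at most $CTd/(B\ell^{10}\varrho^2)\le C/\ell$.

Outside that event, we show by induction that $\|b_t-\beta\|\le\max(R_t,\ell^6\varrho)$. The case $t=0$ is (C3). Put $u=b_{t-1}-\beta$ and $\rho=\max(R_{t-1},\ell^6\varrho)$, and assume $\|u\|\le\rho$. As $\ell^6\varrho\le1$, the step size is $\eta=\max(1,\rho)/\ell$. Hence $\eta\|\Gamma(u)\|\le C\rho/\ell$ and $\eta\|\xi_t\|\le\rho/\ell^2$.

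If $\|u\|\le\rho/2$, then $\|u-\eta\Gamma(u)\|\le\rho(1/2+C/\ell)$. Otherwise $\eta u'\Gamma(u)\ge c\rho^2/\ell$, and so $\|u-\eta\Gamma(u)\|^2\le\rho^2(1-2c/\ell+C/\ell^2)$. In both cases
\[
\|b_t-\beta\|\le(1-c/\ell+\ell^{-2})\rho\le(1-\ell^{-2})\rho,
\]
which completes the induction. Since $R_T\le e^{-\ell^2}$, the error $u_0=\hb_0-\beta$ satisfies $\|u_0\|\le\ell^6\varrho\le\delta$.

\emph{Solver.} Condition on such a $\hb_0$. By (C1),
\[
\big|\pr(|\epsilon-X'u_0|\le\delta\mid X)/(2\delta)-f(0|X)\big|\le K(\delta+|X'u_0|).
\]
With \eqref{trunc}, this gives $\|\E V_t-D\|\le C\delta$. Each summand $A$ of $BV_t$ is positive semidefinite with $\|A\|\le L=d/(2\delta^3)$, so $\|\E A^2\|\le L\|\E A\|\le CL$. The matrix Bernstein inequality gives
\[
\pr(\|V_t-\E V_t\|>\delta)\le2d\exp(-cB\delta^5/d)\le2d\exp(-c\delta^{-5}\ell^{-5})\le n^{-2}.
\]
Hence, with probability at least $1-1/n$, we have $\|V_t-D\|\le C\delta$ for all batches of all solver blocks. Then $\|I-V_t/\ell\|\le1-1/(2K\ell)$. For $w^*=D^{-1}u$, recursion \eqref{solver} reads
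\[
w_t-w^*=(I-V_t/\ell)(w_{t-1}-w^*)+(D-V_t)w^*/\ell.
\]
Therefore $\|w_T-w^*\|\le(e^{-T/(2K\ell)}+C\delta)\|w^*\|\le C\delta\|u\|$ for every $u$. Let $\mathcal E$ be the intersection of the two good events.

\emph{Bias of the pilots.} On $\mathcal E$, taking the expectation over a fresh $X$,
\[
\mu=u_0-M_0\E[\bar X\{F(X'u_0|X)-\tau\}]=(I-M_0\bar D)u_0+O(\|u_0\|^2).
\]
So $\|\mu\|\le C\delta\ell^6\varrho$, which is at most $h_*$ by \eqref{range}. \qed

\subsection{Proof of Proposition \ref{p2}}

All expectations in this subsection are conditional on $\mathcal F$. Fix $x$ with $\|x\|\le\sqrt d/\delta$. Write $h=h(x)$, and drop $x$ from $f$ and $F$. By \eqref{band},
\begin{equation}\label{hb}
h_*\le h\le2\ell\delta^4,\qquad\|x\|/h\le\alpha\sqrt{n\lambda},\qquad\|h(X)\|_{L^{2\kappa+2}}\le C\bar h.
\end{equation}
The pilot has the form
\[
\tb-\beta=\mu+\sum_{j=1}^{2N}a_j\zeta_j,
\]
where $a_j=(1+\ii)/2$ for $j\le N$ and $a_j=(1-\ii)/2$ for $j>N$. Each $\zeta_j$ is a centered copy of $N^{-1}M_0\bar X\psi(Y-X'\hb_0)$. These vectors are real and i.i.d., with $\|\zeta_j\|\le C\sqrt d/(\delta N)$ and $\|\theta'\zeta_j\|_{L^4}\le C/N$. Put $\xi_j=x'\zeta_j/h$ and $W=\sum_ja_j\xi_j$. By \eqref{hb},
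\begin{equation}\label{xi}
|\xi_j|\le C\sqrt\ell\,\delta^4\le1,\qquad\|\xi_j\|_{L^4}\le C\sqrt{\lambda/n}.
\end{equation}

\begin{lemma}\label{l1}
We have $\E e^{4|W|}\le4e^{C_1\alpha\lambda}$. For real $|\omega|\le1$, we have $|\E e^{\ii\omega W}-1|\le C|\omega|^3\ell^{3/2}n^{-1/2}$.
\end{lemma}

\begin{proof}
The variable $e^{4|W|}$ is at most the sum of the four terms $e^{4(\pm\re W\pm\im W)}$. Each has the form $\exp(\sum_j c_j\xi_j)$ with real $|c_j|\le4$. As $\xi_j$ is centered and $|\xi_j|\le1$, its expectation is at most $\exp(CN\E\xi_1^2)\le e^{C_1\alpha\lambda}$.

For $a=(1\pm\ii)/2$ we have $a^2=\pm\ii/2$, so
\[
\E e^{\ii\omega a\xi_1}=1\mp\tfrac{\ii}4\omega^2\E\xi_1^2+O(|\omega|^3\E|\xi_1|^3).
\]
Since $(\E\xi_1^2)^2\le\E|\xi_1|^3$, the product of the two versions is $1+O(|\omega|^3\E|\xi_1|^3)$. Raise it to the power $N$ and use $N\E|\xi_1|^3\le C\ell^{3/2}n^{-1/2}$.
\end{proof}

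Next we record the properties of $H$. Its derivative is $H'(z)=(2\pi)^{-1}\int_{-1}^1\chi(\omega)e^{\ii\omega z}d\omega$, and $\chi$ has zeros of order $\kappa+3$ at $\pm1$. Integration by parts gives, for real $w,y$,
\begin{equation}\label{H1}
|H^{(j)}(w+\ii y)|\le Ce^{|y|}(1+|w|)^{-\kappa-3},\qquad1\le j\le\kappa+2.
\end{equation}
Since $\chi(\omega)=1+O(\omega^{2\kappa})$, Fourier inversion gives $\int H'(w)dw=1$ and $\int w^jH'(w)dw=0$ for $1\le j\le\kappa$. By Cauchy's theorem, $\int H'(w+\ii y)dw=1$. Also $\int H^{(j)}(w+\ii y)dw=0$ for $2\le j\le\kappa+2$. Finally, $H(w+\ii y)=\int_{-\infty}^wH'(t+\ii y)dt$, so
\begin{equation}\label{H2}
|H(w+\ii y)-I\{w>0\}|\le Ce^{|y|}(1+|w|)^{-2}.
\end{equation}
The nonlinear part of the expected score is the entire function
\[
\phi(z)=\E[H(\epsilon/h-z)\mid X=x]+\tau-1+hf(0)z.
\]

\begin{lemma}\label{l2}
For real $u,y,t$, the following hold.
\begin{enumerate}
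\item[(a)] $|\phi'(u+\ii y)|\le Ch^2(1+|u|)e^{|y|}$, and $|\phi^{(j)}(u+\ii y)|\le Ch^2e^{|y|}$ for $2\le j\le\kappa+2$.
\item[(b)] $|\phi(u)|\le C(h^{s+1}+h^2u^2)$.
\item[(c)] $\big|\sum_{k=0}^\kappa\phi^{(k)}(u)t^k/k!-\phi(u+t)\big|\le C|ht|^{s+1}$.
\item[(d)] $|\E\phi^{(k)}(u+W)-\phi^{(k)}(u)|\le C\sqrt h\,\ell^{3/2}n^{-1/2}$ for $0\le k\le\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The integral identities above give, for $j\ge2$,
\begin{align*}
\phi'(u+\ii y)&=h\int H'(w-\ii y)\{f(0)-f(hu+hw)\}\,dw,\\
\phi^{(j)}(u+\ii y)&=(-1)^jh\int H^{(j)}(w-\ii y)\{f(hu+hw)-f(hu)\}\,dw.
\end{align*}
Apply \eqref{H1} and the Lipschitz property of $f$.

(b) Fubini's theorem gives $\phi(u)=-\int H'(w)\{F(hu+hw)-\tau-f(0)hu\}dw$. Expand $F$ at $hu$ to order $\kappa$. The remainder is at most $K|hw|^{s+1}$, and the moments of $H'$ of orders $1,\dots,\kappa$ vanish. Hence $\phi(u)=-\{F(hu)-\tau-f(0)hu\}+O(h^{s+1})$. The expression in braces is at most $Kh^2u^2$ in absolute value.

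(c) Differentiate the formula in (b) $\kappa$ times under the integral. This is permitted by \eqref{H1}, since the derivatives of $f$ grow at most like $|t|^s$. By (C1),
\[
|\phi^{(\kappa)}(u)-\phi^{(\kappa)}(u')|\le Ch^{s+1}|u-u'|^{s-\kappa+1}.
\]
Taylor's theorem gives the claim.

(d) Let $\widehat f(\omega)=\int e^{\ii\omega t}f(t)dt$. The linear term of $\phi$ contributes nothing, because $\E W=0$. The Fourier representation of $H'$ therefore gives
\[
\E\phi^{(k)}(u+W)-\phi^{(k)}(u)=\frac1{2\pi}\int_{-1}^1\chi(\omega)\widehat f(\omega/h)(-\ii\omega)^ke^{-\ii\omega u}\,\frac{\E e^{-\ii\omega W}-1}{\ii\omega}\,d\omega.
\]
The Cauchy--Schwarz inequality and Plancherel's identity yield $\int_{-1}^1|\widehat f(\omega/h)|d\omega\le(4\pi h\int f^2)^{1/2}\le C\sqrt h$. Now apply Lemma \ref{l1}.
\end{proof}

\emph{Decomposition of $R$.} Put
\[
z=\frac{x'(\tb-\beta)}h=\frac{x'\mu}h+W,\qquad t_j=\frac{x'\gamma_j}h,\qquad
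\Pi_x(z,t)=\sum_{k=0}^\kappa\frac{\phi^{(k)}(z)}{k!}\,t_1\cdots t_k.
\]
Let $\Delta=\re\tb+\gamma_1-\beta$, so that $\E\Delta=\nu$ and $\|\Cov(\Delta)\|\le C/N$. By \eqref{score},
\[
\E[\Psi(X,Y)\mid X=x,\tb,\gamma_1,\dots,\gamma_\kappa]=-f(0|x)\,x'\Delta+\re\Pi_x(z,t).
\]
Let $\E_X$ denote integration over a fresh covariate only. Then $R=R^{(1)}+R^{(2)}+R^{(3)}$, where
\[
R^{(1)}=U-S(\cH)-\E[U\mid\tb,\gamma_1,\dots,\gamma_\kappa],\qquad R^{(2)}=(D-\bar D)\Delta,\qquad R^{(3)}=\re\E_X[\bar X\,\Pi_X].
\]
We have $\E R^{(1)}=0$. By \eqref{trunc}, $\|\E R^{(2)}\|\le C\delta^2\|\nu\|$ and $\|\Cov(R^{(2)})\|\le C\delta^4/N$.

To treat the remaining terms, let $\bar\gamma=\E\gamma_1$, so that $\|\bar\gamma\|\le2h_*$. Define
\[
\Lambda(x)=1+\frac{|x'\mu|+|x'\bar\gamma|}{h_*},\qquad
\Theta_x=e^{2|W|}\Big\{\Lambda(x)+\prod_{j=1}^\kappa(1+|t_j|)\Big\}.
\]
By (C2), $\|\Lambda(X)\|_{L^{2\kappa+2}}\le C$. By \eqref{hb}, $\Var(t_j)\le C\alpha^2n\lambda/N\le C\ell$, and so $\E(1+|t_j|)^2\le C\ell\Lambda(x)^2$. Independence and Lemma \ref{l1} now give
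\begin{equation}\label{Theta}
\E\Theta_x^2\le Ce^{C_1\alpha\lambda}\ell^\kappa\Lambda(x)^{2\kappa}.
\end{equation}
Since $1+|z|\le\Lambda(x)e^{|W|}$, Lemma \ref{l2}(a) implies
\begin{equation}\label{der}
\max_j|\partial_{t_j}\Pi_x(z,t)|+|\partial_z\Pi_x(z,t)|+\sup_{|z'-z|\le1}|\partial_z^2\Pi_x(z',t)|\le Ch^2\Theta_x.
\end{equation}

\emph{Mean of $R^{(3)}$.} Put $u=x'\mu/h$ and $\bar t=x'\bar\gamma/h$. By independence, $\E\Pi_x=\sum_k\E\phi^{(k)}(u+W)\,\bar t^{\,k}/k!$. Apply parts (d), (c) and (b) of Lemma \ref{l2} in this order, noting that $h(u+\bar t)=x'\nu$. We obtain
\[
|\E\Pi_x|\le C\big\{\sqrt h\,\ell^{3/2}n^{-1/2}\Lambda(x)^\kappa+|x'\bar\gamma|^{s+1}+h^{s+1}+|x'\nu|^2\big\}.
\]
Here $\sqrt h\,\ell^{3/2}\le C\ell^2\delta^2\le C\delta$. Multiply by $|\theta'x|$ and integrate. H\"older's inequality, (C2) and \eqref{hb} give
\[
\|\E R^{(3)}\|\le C(\delta/\sqrt n+\bar h^{s+1}+\|\nu\|^2).
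\]
As $\|\nu\|\le h_*\le\delta$, the bound on $\E R$ follows.

\emph{Variance of $R^{(1)}$.} Put $w=\epsilon/h-\re z$. By \eqref{H1} and \eqref{H2},
\[
|\Psi-\psi(\epsilon)|\le I\{|\epsilon|\le h|z|\}+Ce^{|W|}(1+|w|)^{-2}\prod_j(1+|t_j|).
\]
The density of $\epsilon$ is bounded, so the integral of the square over $\epsilon$ is at most $Ch\Theta_x^2$. Given the pilot and the corrections, $R^{(1)}$ is a centered i.i.d.\ average. Hence, by \eqref{trunc}, \eqref{hb} and \eqref{Theta},
\begin{align*}
N\Var(\theta'R^{(1)})&\le\E\{\theta'\bar X\,\Psi-\theta'X\psi(\epsilon)\}^2\\
&\le C\delta^2+Ce^{C_1\alpha\lambda}\ell^{\kappa+1}\delta^4\,\E[(\theta'X)^2\Lambda(X)^{2\kappa}]\le Ce^{C_1\alpha\lambda}\delta^2.
\end{align*}

\emph{Variance of $R^{(3)}$.} We apply the Efron--Stein inequality to the real part of $\Xi=\E_X[\theta'\bar X\,\Pi_X]$, as a function of the independent vectors $\gamma_1,\dots,\gamma_\kappa,\zeta_1,\dots,\zeta_{2N}$.

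First consider a random complex function $A$ with $|A(x)|\le Ch(x)\Theta_x$, and put $G=\E_X[(\theta'\bar X)A(X)X]$. H\"older's inequality with exponents $4,4,2$ gives $\|G\|^2\le C\E_X[|A(X)|^2I\{\|X\|\le\sqrt d/\delta\}]$. Therefore
\begin{equation}\label{G}
\E\|G\|^2\le Ce^{C_1\alpha\lambda}\ell^{\kappa+2}\delta^8\le Ce^{C_1\alpha\lambda}\delta^2.
\end{equation}

The function $\Xi$ is affine in $\gamma_j$. Replacing $\gamma_j$ by $\bar\gamma$ changes it by $G'(\gamma_j-\bar\gamma)$, where $G$ corresponds to $A=\partial_{t_j}\Pi/h$ and is independent of $\gamma_j$. By \eqref{der} and \eqref{G}, the second moment of this change is at most $Ce^{C_1\alpha\lambda}\delta^2/N$.

Now replace $\zeta_j$ by $0$. Let $z_j=z-a_j\xi_j$, and let $\Theta_{x,j}$ be $\Theta_x$ with $W-a_j\xi_j$ in place of $W$. Then $\Theta_{x,j}\le e^2\Theta_x$, and \eqref{der} holds for the pair $(z_j,\Theta_{x,j})$. Taylor's theorem gives
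\[
\Pi_x(z,t)-\Pi_x(z_j,t)=a_j\xi_j\,\partial_z\Pi_x(z_j,t)+O(h^2\xi_j^2\Theta_{x,j}).
\]
The first term changes $\Xi$ by $a_jG'\zeta_j$, where $G$ corresponds to $A=\partial_z\Pi(z_j,t)/h$ and is independent of $\zeta_j$. Its second moment is at most $Ce^{C_1\alpha\lambda}\delta^2/N^2$. For the second term, use Minkowski's integral inequality and the independence of $\xi_j$ and $\Theta_{x,j}$ at fixed $x$. By \eqref{xi} and \eqref{Theta}, its contribution has $L^2$ norm at most
\[
C\,\E_X\big[|\theta'\bar X|\,h(X)^2\,\|\xi_j\|_{L^4}^2\,\|\Theta_{X,j}\|_{L^2}\big]
\le Ce^{C_1\alpha\lambda/2}\,\frac{\ell^{3+\kappa/2}\delta^8}n\le Ce^{C_1\alpha\lambda/2}\,\frac\delta N.
\]
Summing over the $\kappa+2N$ variables gives $\Var(\theta'R^{(3)})\le Ce^{C_1\alpha\lambda}\delta^2/N$. The three variance bounds prove the bound on $\Cov(R)$. \qed

\subsection{Proof of Theorem \ref{t1}}

Work conditionally on $\mathcal F$, on the event $\mathcal E$. The corrections produced in a round are i.i.d., because they use disjoint observations and the same matrix $M_g$. They are also independent of all unused pilots and blocks. Let $\nu_g$ be $\mu$ plus their common mean after round $g$, so that $\nu_0=\mu$.

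Whenever Proposition \ref{p2} applies in round $g$, \eqref{update} gives
\begin{equation}\label{rec}
\re\tb+\gamma^+-\beta=M_gS(\cH)+(I-M_gD)(\re\tb+\gamma_1-\beta)+M_gR.
\end{equation}
The left side has mean $\nu_g$. By Proposition \ref{p1},
\begin{equation}\label{nu}
\|\nu_g\|\le C(\delta\|\nu_{g-1}\|+\bar h^{s+1}+\delta/\sqrt n).
\end{equation}
If $\|\nu_{g-1}\|\le h_*$, the right side is at most $C(\delta h_*+\ell^2\varrho^2+\delta\varrho)\le h_*$. For $g<q$ we have $\lambda=1$, so \eqref{rec} also gives $\|\Cov(\gamma^+)\|\le C/N$. The number of rounds is fixed. By induction, the hypotheses of Proposition \ref{p2} therefore hold in every round, with a constant $C_0$ that depends only on $(s,K,\tau)$.

We have $\bar h=\sqrt\ell\,h_*$ in rounds $g<q$ and $\bar h=h_*$ in round $q$. Iterating \eqref{nu} gives
\[
\|\nu_q\|\le C\big(\delta^q\|\mu\|+\delta\ell^{(s+1)/2}h_*^{s+1}+h_*^{s+1}+\delta/\sqrt n\big).
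\]
Since $\delta^q=\varrho^\kappa\le\varrho^s$, we have $\delta^q\|\mu\|\le C\delta\ell^{6+(s+1)/2}h_*^{s+1}$. Thus \eqref{range} yields $\|\nu_q\|\le C(h_*^{s+1}+\delta/\sqrt n)$.

By \eqref{rec} in round $q$, the vector $\hb-\beta-D^{-1}S(\cH_*)$ has mean $\nu_q$, and its covariance has norm at most $Cn^{C_1\alpha}\delta^2/N$. Choose $\alpha_0\le1/\{40(s+1)C_1\}$. We claim that
\[
n^{C_1\alpha}\delta^2/N\le C(\alpha/n+h_*^{2s+2}).
\]
If $\delta\le n^{-C_1\alpha}$, the left side is at most $\delta/N\le2\alpha/n$, because $\delta\le\alpha^2$. Otherwise $h_*\ge n^{-5C_1\alpha}/\sqrt\ell$, and so $h_*^{2s+2}\ge n^{-1/4}\ell^{-s-1}\ge n^{-1/2}$. The left side is then at most $2\ell n^{C_1\alpha-1}\le n^{-1/2}$. This proves the claim.

Finally, without conditioning,
\[
\E\{v'D^{-1}(S(\cH_*)-S_n)\}^2=\sigma_v^2\big(|\cH_*|^{-1}-n^{-1}\big)\le C\alpha/n
\]
for every unit vector $v$. Since $\delta^2\le\alpha$ and $h_*^2=d/(\alpha^2n\log n)$, the theorem follows. \qed

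\subsection{Proof of Theorems \ref{t2}(i) and \ref{t3}(i)}

Let $\eta_n=d/(n^{s/(s+1)}\ell)\to0$. For large $n$, \eqref{range} holds and $\alpha\le\alpha_0$. Theorem \ref{t1} gives, uniformly over $\cP$ and over unit vectors $v$,
\[
n\,\E[(v'r_n)^2I_{\mathcal E}]\le C\{\alpha+(\eta_n/\alpha^2)^{s+1}\}\le C\{\alpha+\eta_n^{(s+1)/3}\}\to0.
\]
The variables $v'D^{-1}X_i\psi(\epsilon_i)$ are i.i.d.\ and centered, with variance $\sigma_v^2\ge c$ and bounded third absolute moments. The Berry--Esseen theorem and $\pr(\mathcal E)\to1$ give \eqref{unif}. Given $\mathcal F$ and on $\mathcal E$, the estimator $\widehat\sigma_v^2$ has mean $\sigma_v^2+O(\delta)$ and variance $O(1/n)$, by Proposition \ref{p1} and (C2). It is therefore uniformly consistent, which proves Theorem \ref{t2}(i).

Theorem \ref{t3}(i) follows from Theorem \ref{t1} with $\alpha=\alpha_0$, the bound $\E(v'D^{-1}S_n)^2\le C/n$, and Chebyshev's inequality. \qed

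\section{Limitation of all estimators}\label{app:low}

\subsection{Two indistinguishable mixtures}

Assume $p\ge4\ell$. Let $X=(1,Z')'$ with $Z\sim N(0,I_p)$, and let $Y=Z'b+e$ with $e$ independent of $Z$. The slope $b$ is drawn once, uniformly from the centered ball of radius $\rho=\frac12\sqrt{\min(p,n)/n}$. The density of $e$ is one of
\[
f_0(t)=\Phi'\big(t+\Phi^{-1}(\tau)\big),\qquad f_1=f_0+g,\qquad\text{where } g(t)=h^se^{-t^2}\sin(t/h).
\]
In this appendix $h=c_1\rho/\sqrt{32\ell}$, with a constant $c_1\in(0,1)$ chosen below. Note that $h\to0$.

The function $g$ is odd and $|g|\le Ch^sf_0\le f_0/2$, so $f_1$ is a density. We have $\|g^{(j)}\|_\infty\le Ch^{s-j}$ for $0\le j\le\kappa$. In particular $g$ is $C$-Lipschitz, and
\[
|g^{(\kappa-1)}(t)-g^{(\kappa-1)}(t')|\le C\min(h^{s-\kappa+1},h^{s-\kappa}|t-t'|)\le C|t-t'|^{s-\kappa+1}.
\]
The $\tau$-quantile of $f_0$ is $0$. Two integrations by parts give $\int_{-\infty}^0g=-h^{s+1}(1+O(h))$. Since $f_1\to f_0$ uniformly, the $\tau$-quantile $\vartheta$ of $f_1$ satisfies
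\begin{equation}\label{gap}
\vartheta=\frac{h^{s+1}}{f_0(0)}(1+o(1))\ge c\Big(\frac{\min(p,n)}{n\log n}\Big)^{(s+1)/2}.
\end{equation}
The two models have $\beta=(0,b')'$, $D=f_0(0)I$ and $\beta=(\vartheta,b')'$, $D=f_1(\vartheta)I$, respectively. For every $b$ in the ball, both belong to $\cP$ once $K\ge K_0(s,\tau)$.

For $0\le i\le n$, let $\mathbb Q_i$ be the law of the sample, averaged over $b$, when the first $i$ errors have density $f_1$ and the others have density $f_0$. Thus $\mathbb Q_0$ and $\mathbb Q_n$ are mixtures of models in $\cP$ with intercepts $0$ and $\vartheta$.

\begin{proposition}\label{p3}
For a suitable $c_1$, the total variation distance satisfies $\mathrm{TV}(\mathbb Q_0,\mathbb Q_n)\le C\sqrt\ell/n$.
\end{proposition}

\begin{proof}
We compare $\mathbb Q_{i-1}$ with $\mathbb Q_i$. Let $\mathcal D$ be the sample without its $i$th observation. The triple $(b,\mathcal D,Z_i)$ has the same law in both cases, and $Z_i$ is independent of $(b,\mathcal D)$. Let $\pi$ be the posterior law of $b$ given $\mathcal D$. Then
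\begin{equation}\label{tv}
\mathrm{TV}(\mathbb Q_{i-1},\mathbb Q_i)=\frac12\,\E\int|\bar g(y)|\,dy,\qquad\bar g(y)=\int g(y-Z_i'u)\,\pi(du).
\end{equation}
Let $b^*$ be drawn from $\pi$, independently of $b$ given $\mathcal D$. Plancherel's identity and integration over $Z_i$ give
\begin{equation}\label{planch}
\E\int\bar g^2=\frac1{2\pi}\int|\widehat g(\omega)|^2\,\E e^{-\omega^2\|b-b^*\|^2/2}\,d\omega.
\end{equation}

We next show that $b^*$ is rarely close to $b$. Each $f\in\{f_0,f_1\}$ satisfies $f\ge f_0/2$ and $|f'(t)|\le C(1+|t|)f_0(t)$. Using $f_0(t-w)^2/f_0(t)=e^{w^2}f_0(t-2w)$, we obtain
\[
\int\frac{\{f(t-u)-f(t)\}^2}{f(t)}\,dt\le u^2\sup_{|w|\le|u|}\int\frac{2f'(t-w)^2}{f_0(t)}\,dt\le Cu^2(1+u^2)e^{u^2}.
\]
For $u=Z'b$ with $\|b\|\le\rho\le1/2$, the expectation of the right side is at most $C\rho^2$.

Consider the reference law under which $b$ has its prior, $\mathcal D$ is generated independently with slope zero and the same error densities, and $b^*$ is drawn from $\mathcal D$ by the same kernel $\pi$. The likelihood ratio of the actual law of $(b,\mathcal D,b^*)$ to this one has second moment at most $(1+C\rho^2)^n\le e^{C_2p}$. Here $C_2$ does not depend on $c_1$. Under the reference law, $b^*$ is independent of $b$, so comparing volumes shows that $\|b-b^*\|\le c_1\rho$ has probability at most $c_1^p$. Take $c_1=e^{-C_2-2}$. The Cauchy--Schwarz inequality gives
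\[
\pr(\|b-b^*\|\le c_1\rho)\le(e^{C_2p}c_1^p)^{1/2}=e^{-p}\le n^{-4}.
\]

For $|\omega|\ge1/(2h)$, it follows that
\[
\E e^{-\omega^2\|b-b^*\|^2/2}\le n^{-4}+e^{-c_1^2\rho^2/(8h^2)}=2n^{-4}.
\]
Moreover, $|\widehat g(\omega)|\le\sqrt\pi\,e^{-(|\omega|-1/h)^2/4}$. The frequencies $|\omega|<1/(2h)$ thus contribute at most $Ce^{-1/(8h^2)}\le Cn^{-4}$ to \eqref{planch}. Hence $\E\int\bar g^2\le Cn^{-4}$, and
\[
\E\int|\bar g|\le\sqrt{2\ell}\,\Big(\E\int\bar g^2\Big)^{1/2}+\E\int_{|y|>\ell}|g(y-Z_i'b)|\,dy\le C\sqrt\ell\,n^{-2}+Ce^{-\ell^2/4}.
\]
Insert this in \eqref{tv} and sum over $i$.
\end{proof}

\subsection{Proof of Theorems \ref{t2}(ii) and \ref{t3}(ii)}

For Theorem \ref{t2}(ii), pass to a subsequence along which $p/(n^{s/(s+1)}\ell)$ is bounded away from zero. By \eqref{gap}, $\sqrt n\,\vartheta$ is bounded away from zero as well. Suppose that an estimator $\widehat T$ of the intercept satisfies \eqref{unif}. The convergence is uniform, so we may average over $b$. Since $\sigma_{e_1}\le C$, this gives
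\[
\mathbb Q_n(\widehat T\le\vartheta)\to1/2,\qquad\liminf_n\mathbb Q_0(\widehat T\le\vartheta)>1/2.
\]
These two statements contradict Proposition \ref{p3}.

For Theorem \ref{t3}(ii), if $p\ge4\ell$, then
\[
\mathbb Q_0(|\widehat T|\ge\vartheta/2)+\mathbb Q_n(|\widehat T-\vartheta|\ge\vartheta/2)\ge1-C\sqrt\ell/n.
\]
By \eqref{gap}, this proves the bound for the second term of $\Delta_n$. If $p<4\ell$, that term is $O(1/n)$ and can be ignored. For the first term, compare the two models with slope zero, error density $f_0$, and intercepts $0$ and $1/(2\sqrt n)$. By Pinsker's inequality, their sample laws are at total variation distance at most $1/4$. In one of them, the error of $\widehat T$ is therefore at least $1/(4\sqrt n)$ with probability at least $3/8$. Using the larger of the two terms completes the proof. \qed

\begin{remark}[Slope coefficients]
The intercept plays no special role. Replace one Gaussian covariate by an independent random sign $\xi$. In the second model, use the error density $f_1$ when $\xi=1$ and $f_0$ when $\xi=-1$. The conditional $\tau$-quantile is then $Z'b+\vartheta(1+\xi)/2$, so the coefficient of $\xi$ moves by $\vartheta/2$. Given the signs, the proof of Proposition \ref{p3} applies with $p-1$ in place of $p$. Both lower bounds therefore hold for this slope coefficient too.
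\end{remark}

\end{document}
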